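\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Laz}{\mathbb{L}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}

\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[subsection]{Example}
\newtheorem{rem}[subsection]{Remark}

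\let\geq=\geqslant
\let\leq=\leqslant

\begin{document}

\title[Denominators of the minimal class]{Denominators of the minimal class and integral one-cycles on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a principally polarized abelian variety $(X,\theta)$ of dimension~$g$ over an algebraically closed field, the class $M_g\cdot\theta^{g-1}/(g-1)!$ in $\CH_1(X)_\Q$ is represented by a cycle with integer coefficients, where $M_g=\prod_p p^{\lfloor\log_p g\rfloor^2}=\exp(g+o(g))$. As a consequence, on any abelian variety of dimension~$g$ the number $M_g$ clears the denominators in the Fourier transform of every divisor class, and the integral Hodge conjecture for one-cycles holds up to the factor~$M_g$. The factor known until now was $(g-1)!$. Combined with the lower bound of Engel and Schreieder, this shows that the least algebraic multiple of the minimal curve class on a very general principally polarized abelian variety grows exponentially with~$g$, and not factorially.
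\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Let $X$ be a principally polarized abelian variety of dimension~$g$ over an algebraically closed field, and let $\theta\in\CH^1(X)_\Q$ be the class of a symmetric theta divisor. Up to sign, the Fourier transform of~$\theta$ is the minimal class $\gamma=\theta^{g-1}/(g-1)!$ in $\CH_1(X)_\Q$. Its cohomology class is integral and indivisible. We ask which multiples of~$\gamma$ come from cycles with integer coefficients.

This one class controls the integrality of Fourier duality. Moonen and Polishchuk~\cite{MP} constructed divided powers for the Pontryagin product and showed that the Fourier transform can be built from~$\gamma$ by means of these. They applied this to hyperelliptic Jacobians, where $\gamma$ is the class of a curve, and asked what happens in general over an algebraically closed field. Over the complex numbers, Beckmann and de Gaay Fortman~\cite{BdGF} proved that algebraicity of the cohomology class of~$\gamma$ is equivalent to the integral Hodge conjecture for one-cycles on~$X$. Integral versions of Fourier duality are available after inverting $(2g+1)!$, see~\cite{HHLMMM}, and in \'etale Chow groups, see~\cite{Kahn}.

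In the ordinary Chow groups some denominator is unavoidable. Write $N_g$ for the least positive integer such that the cohomology class of $N_g\cdot\gamma$ is algebraic on a very general complex~$X$. Engel, de Gaay Fortman and Schreieder \cite{EGFS}, \cite{EGFS6} proved that $N_4=N_5=2$ and $N_6=6$; the curves that realize these values come from Prym and Prym--Tyurin constructions. Engel and Schreieder~\cite{ES} then showed that $N_g$ is divisible by every prime $p\leq g/2$, so that it grows at least exponentially. In the other direction, the only bound for general~$g$ of which we are aware is the one recorded in~\cite{ES}: intersecting theta divisors shows that $N_g$ divides $(g-1)!$.

The main result of this paper is that the true order of growth is exponential. Put
$$
M_g:=\prod_{p\leq g}\,p^{\lfloor\log_p g\rfloor^2}\, ,
$$
the product being taken over primes; then $\log M_g=g+o(g)$. We prove that $M_g\cdot\gamma$ lies in the image of $\CH_1(X)$, for every~$X$ and in every characteristic; see Theorem~\ref{main-thm}. Thus, modulo torsion, the complete intersection $\theta^{g-1}$ is divisible in the Chow group by all but an exponential part of $(g-1)!$. Together with~\cite{ES} this gives
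$$
\bigl(\tfrac12+o(1)\bigr)\cdot g\;\leq\;\log N_g\;\leq\;\bigl(1+o(1)\bigr)\cdot g\, ,
$$
and it shows that each prime~$p$ with $\sqrt g<p\leq g/2$ divides $N_g$ exactly once. There is a similar result for cycles of any fixed dimension; see Cor.~\ref{growth-cor}.

The idea of the proof is to work one prime at a time and to use a Riemann--Roch theorem for a formal group of large height. For a power~$q$ of~$p$, the theta group of level~$q$ gives a bundle $\pi\colon W\to X$ with fibre $(\P^{q-1})^g$, and a line bundle on~$W$ whose first Chern class involves $\theta/q$. We push forward a power series in this Chern class, multiplied by the Todd class of the Honda formal group of height~$n$. On~$W$, which has large dimension, these classes have denominators. But the algebraic cobordism of~$X$ is generated by varieties of dimension at most~$g$, and if $p^n>g$ the Todd classes of such varieties do not affect cycles of positive dimension. So the push-forward to~$X$ is $p$-integral in positive dimensions (Theorem~\ref{integrality-thm}). We compute in Section~\ref{segre-sec} that its one-dimensional component is $q\cdot c\cdot\gamma$, where $c$ is a coefficient in a power of the $g$-fold formal sum. With the right choices $c$ is a $p$-adic unit (Proposition~\ref{unit-prop}).

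The ingredients have their own history. Theorem~\ref{integrality-thm} is a direct consequence of the generalized degree formula of Levine and Morel~\cite{LM}. Cobordism and Morava $K$-theory have been used to obtain information on Chow groups by Vishik~\cite{Vishik} and by Sechin and Semenov~\cite{SS}, among others, and products of Severi--Brauer varieties serve as a source of cycles in the work of Karpenko~\cite{Karpenko}. The congruence behind Proposition~\ref{unit-prop} is the relation of Ravenel and Wilson~\cite{RW} in the Morava $K$-homology of $\mathbb{C}\P^\infty$.

Our last results concern abelian varieties that need not have a principal polarization. In Theorem~\ref{fourier-thm} we show that $M_g\cdot\FF(D)$ is integral for every divisor class~$D$. It follows that the integral Hodge and Tate conjectures for one-cycles hold up to the factor~$M_g$, and that every complex abelian variety is a direct factor of a product of Jacobians up to a factor that is exponential in its dimension; see Cor.~\ref{hodge-cor} and Cor.~\ref{jac-cor}.

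\smallskip
We call a class in $\CH(Y)_\Q$ \emph{integral} if it is in the image of $\CH(Y)$, and \emph{$p$-integral} if it is in the image of $\CH(Y)\otimes\Zp$. A class is integral if and only if it is $p$-integral for all primes~$p$.


\section{The Honda formal group and integrality of cycle classes}
\label{honda-sec}

\subsection{}
\label{honda-setup}
Fix a prime~$p$ and an integer $n\geq2$. Let
$$
\ell(y):=\sum_{i\geq0}\,\frac{y^{p^{ni}}}{p^i}\in\Q[[y]]\, ,
$$
and let $e(x)\in\Q[[x]]$ be its inverse under composition. The series
$$
F(y_1,y_2):=e\bigl(\ell(y_1)+\ell(y_2)\bigr)
$$
has coefficients in~$\Zp$; see \cite{Honda} or \cite{Hazewinkel}, \S~2. It is the Honda formal group law of height~$n$. Consequently the series
$$
S_g(y_1,\ldots,y_g):=e\bigl(\ell(y_1)+\cdots+\ell(y_g)\bigr)
\qquad\text{and}\qquad
[p](y):=e\bigl(p\cdot\ell(y)\bigr)
$$
also have coefficients in~$\Zp$. We need three standard properties.

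\begin{lem}
\label{honda-lem}
\textup{(i)} The derivative $\ell'(y)$ is a unit in $\Zp[[y]]$.

\textup{(ii)} We have $e(x)\equiv x$ modulo~$x^{p^n}$.

\textup{(iii)} We have $[p](y)\equiv y^{p^n}$ modulo~$p$.
\end{lem}

\begin{proof}
Parts (i) and (ii) are immediate from the formula for~$\ell$. For~(iii), note that $\ell(py)/p$ lies in $y+y^2\,\Zp[[y]]$. The same is then true of its inverse under composition, which is $e(py)/p$; so $e(py)\equiv0$ modulo~$p$. The identity $p\cdot\ell(y)=py+\ell(y^{p^n})$ gives $[p](y)=F\bigl(e(py),y^{p^n}\bigr)$, and the assertion follows.
\end{proof}

For positive integers $g$, $q$ and~$s$, let $c(g,q,s)\in\Zp$ be the coefficient of $(y_1\cdots y_g)^q$ in the power series $S_g(y_1,\ldots,y_g)^s$.

\begin{prop}
\label{unit-prop}
Let $m=n-1$ and $q=p^{m^2}$. If $1\leq g<p^n$, there is an integer $s\geq1$ such that $c(g,q,s)$ is a unit in~$\Zp$.
\end{prop}

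\begin{proof}
Define polynomials $P_j\in\Q[t]$ by
$$
E(y):=\exp\bigl(t\cdot\ell(y)\bigr)=\sum_{j\geq0}\,P_j\cdot y^j\, .
$$
The leading term of $P_j$ is $t^j/j!$, so the $P_j$ are linearly independent. Let $R\subset\Q[t]$ be the free $\Zp$-module that they span. Since $E(y_1)E(y_2)=\sum_jP_j\cdot F(y_1,y_2)^j$, the module~$R$ is a subring of~$\Q[t]$. In the same way, taking the coefficient of $(y_1\cdots y_g)^q$ in $E(y_1)\cdots E(y_g)=\sum_jP_j\cdot S_g^j$ gives
\begin{equation}
\label{Pq-power}
P_q^{\,g}=\sum_{j\geq1}\,c(g,q,j)\cdot P_j\, .
\end{equation}

In $R[[y]]$ we have $E(y)^p=E\bigl([p](y)\bigr)$. Reducing modulo~$p$ and using Lemma~\ref{honda-lem}(iii), we get $\sum_jP_j^{\,p}\,y^{pj}\equiv\sum_jP_j\,y^{p^nj}$. Hence
\begin{equation}
\label{RW-rel}
(P_{p^mj})^p\equiv P_j\pmod{pR}\qquad\text{for all $j\geq0$.}
\end{equation}
(Compare \cite{RW}, \S~5.) For $0\leq i\leq m$ put $q_i:=p^{m(m-i)}$. Then $q_0=q$, and \eqref{RW-rel} gives $(P_q)^{p^i}\equiv P_{q_i}$ by induction on~$i$. Write $g=a_0+a_1p+\cdots+a_mp^m$ with $0\leq a_i<p$. We obtain
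\begin{equation}
\label{digits}
P_q^{\,g}\equiv\prod_{i=0}^m\,(P_{q_i})^{a_i}\pmod{pR}\, .
\end{equation}

The right hand side is a polynomial of degree $s:=\sum_ia_iq_i$. When we expand it in the basis~$\{P_j\}$, a comparison of leading terms shows that the coefficient of~$P_s$ is
$$
u:=\frac{s!}{\prod_i\,(q_i!)^{a_i}}\, .
$$
As $m\geq1$, the $q_i$ are distinct powers of~$p$, so the sum of the digits of~$s$ in base~$p$ is $\sum_ia_i$. By Legendre's formula, the numerator and the denominator of~$u$ both have $p$-adic valuation $\sum_ia_i(q_i-1)/(p-1)$. Thus $u$ is a unit. By \eqref{Pq-power} and~\eqref{digits} we have $c(g,q,s)\equiv u$ modulo~$p$.
\end{proof}

\subsection{Algebraic cobordism}
\label{cobordism}
Let $k$ be a field of characteristic~$0$, and let $\Omega^*$ denote algebraic cobordism of smooth quasi-projective $k$-schemes. We use the following results of Levine and Morel.

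\begin{itemize}
\item[(a)] The theory $\Omega^*$ is the universal oriented cohomology theory (\cite{LM}, Thm.~1.2.6).
\item[(b)] The ring $\Omega^*(k)$ is the Lazard ring~$\Laz$. In particular it is generated by the coefficients of the formal group law of~$\Omega^*$ (\cite{LM}, Thm.~1.2.7).
\item[(c)] If $Y$ is a smooth projective variety, then $\Omega^*(Y)$ is generated as an $\Laz$-module by classes $[Z\to Y]$ with $Z$ smooth, projective, irreducible and of dimension at most $\dim(Y)$ (\cite{LM}, Thm.~4.4.7 and Cor.~4.4.8).
\end{itemize}

For a vector bundle~$V$ with Chern roots $x_1,\ldots,x_r$, define its \emph{Todd class with respect to~$F$} in the rational Chow ring by
$$
\Td_F(V):=\prod_{i=1}^r\,\frac{x_i}{e(x_i)}\, .
$$
If $Y$ is smooth we write $\Td_F(Y)$ for $\Td_F(T_Y)$. By Lemma~\ref{honda-lem}(ii), the class $\Td_F(V)-1$ has no components of codimension less than $p^n-1$.

\begin{thm}
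\label{integrality-thm}
Let $\pi\colon W\to Y$ be a morphism of smooth projective varieties over a field of characteristic~$0$, and assume that $\dim(Y)<p^n$. Let $N$ be a line bundle on~$W$ and let $f\in\Zp[[y]]$. Then all components of positive dimension of the class
\begin{equation}
\label{pushforward-class}
\pi_*\Bigl(\Td_F(W)\cdot f\bigl(e(c_1(N))\bigr)\Bigr)\in\CH(Y)_\Q
\end{equation}
are $p$-integral.
\end{thm}

Note that no bound is imposed on the dimension of~$W$.

\begin{proof}
Equip the rational Chow rings with their usual pull-back maps and, for a projective morphism $a\colon Z\to Z'$ of smooth varieties, with the push-forward
$$
a_!(\alpha):=\Td_F(Z')^{-1}\cdot a_*\bigl(\Td_F(Z)\cdot\alpha\bigr)\, .
$$
This is the standard twist of an oriented cohomology theory by a multiplicative characteristic class, and it is again such a theory; see \cite{LM}, Section~4.1. (To respect the grading one adjoins a variable~$b$ of degree~$-1$ and uses $b^{-1}e(bx)$ in place of~$e(x)$. Afterwards we set $b=1$.) The first Chern class of a line bundle~$L$ in the twisted theory is $c_1(L)\cdot\Td_F(L)^{-1}=e\bigl(c_1(L)\bigr)$, so its formal group law is~$F$.

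By \ref{cobordism}(a) we obtain ring homomorphisms $\rho\colon\Omega^*(Z)\to\CH(Z)_\Q$ that commute with pull-backs and satisfy
$$
\rho\circ a_*=a_!\circ\rho\qquad\text{and}\qquad\rho\bigl(c_1^\Omega(L)\bigr)=e\bigl(c_1(L)\bigr)\, .
$$
The map~$\rho$ sends the formal group law of~$\Omega^*$ to~$F$. By \ref{cobordism}(b) it follows that $\rho(\Laz)\subset\Zp$.

As $c_1^\Omega(N)$ is nilpotent, we can form $\xi:=\pi_*f\bigl(c_1^\Omega(N)\bigr)\in\Omega^*(Y)\otimes\Zp$. The class~\eqref{pushforward-class} equals $\Td_F(Y)\cdot\rho(\xi)$. By \ref{cobordism}(c) we can write $\xi=\sum_i\lambda_i\cdot[a_i\colon Z_i\to Y]$ with $\lambda_i\in\Laz\otimes\Zp$ and $\dim(Z_i)\leq p^n-1$. Therefore
$$
\Td_F(Y)\cdot\rho(\xi)=\sum_i\,\rho(\lambda_i)\cdot a_{i,*}\Td_F(Z_i)\, .
$$
The difference $\Td_F(Z_i)-[Z_i]$ lies in codimension at least $p^n-1$, so it is a class of dimension~$0$. Hence in positive dimensions \eqref{pushforward-class} agrees with $\sum_i\rho(\lambda_i)\cdot a_{i,*}[Z_i]$, which is $p$-integral.
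\end{proof}


\section{Intersection theory on twisted products of projective spaces}
\label{segre-sec}

\subsection{}
\label{theta-setup}
In this section $k$ is algebraically closed of characteristic~$0$, and $X$ is a principally polarized abelian variety of dimension~$g$ over~$k$. Choose a symmetric line bundle~$L$ that defines the polarization, and let $\theta:=c_1(L)\in\CH^1(X)_\Q$. Let $q$ be a positive integer, and let $q_X\colon X\to X$ be multiplication by~$q$. Since $L$ is symmetric, $q_X^*\theta=q^2\cdot\theta$.

Write $P:=(\P^{q-1})^g$, and let $h_1,\ldots,h_g$ be the hyperplane classes of the factors. We use the same symbols $\theta$ and~$h_i$ for the pull-backs of these classes to $X\times P$.

\begin{lem}
\label{W-lem}
There exist a smooth projective variety~$W$, a line bundle~$N$ on~$W$, and a Cartesian diagram
$$
\begin{matrix}
X\times P & \xrightarrow{\quad\nu\quad} & W\\
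\llap{$\scriptstyle\pr_1$}\Big\downarrow && \Big\downarrow\rlap{$\scriptstyle\pi$}\\
X & \xrightarrow{\quad q_X\quad} & X
\end{matrix}
$$
such that $\nu^*c_1(N)=q\theta+h_1+\cdots+h_g$.
\end{lem}

\begin{proof}
We use the theory of theta groups; see \cite{Mumford}, \S~23 and \cite{MumfordEq}, \S~1. The theta group of~$L^q$ is a central extension
$$
1\longrightarrow\Gm\longrightarrow G\longrightarrow X[q]\longrightarrow0\, .
$$
It acts on~$L^q$, compatibly with the action of $X[q]$ on~$X$ by translations, and $\Gm$ acts with weight~$1$. The commutator pairing on~$X[q]$ is perfect. A symplectic basis gives an orthogonal decomposition $X[q]=K_1\times\cdots\times K_g$ with $K_i\cong(\Z/q\Z)^2$. Let $G_i\subset G$ be the inverse image of~$K_i$. The subgroups~$G_i$ commute with each other, so $G_1\times\cdots\times G_g$ acts on~$L^q$ through the product map to~$G$.

Each $G_i$ is a Heisenberg group, and has a representation~$V_i$ of dimension~$q$ on which $\Gm$ acts with weight~$1$. Identify the $i$th factor of~$P$ with the space of lines in~$V_i$. Then $K_i$ acts on this factor, and $G_i$ acts on its line bundle $\OO(1)$, with $\Gm$ acting with weight~$-1$. We obtain an action of $G_1\times\cdots\times G_g$ on the line bundle
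$$
L^q\boxtimes\OO(1)\boxtimes\cdots\boxtimes\OO(1)
$$
on $X\times P$ in which each of the $g$ copies of~$\Gm$ acts trivially. In other words, this line bundle is equivariant for the diagonal action of~$X[q]$ on $X\times P$.

This action is free. So the quotient $W:=(X\times P)/X[q]$ is smooth and projective, and the line bundle descends to a line bundle~$N$ on~$W$. Let $\nu$ be the quotient map and let $\pi$ be the morphism induced by $q_X\circ\pr_1$. The diagram is Cartesian because $\nu$ and~$q_X$ are torsors under~$X[q]$ and $\pr_1$ is equivariant.
\end{proof}

We return to the notation of Section~\ref{honda-sec}, and write $\int_P$ for the degree map on $\CH(P)_\Q$.

\begin{lem}
\label{residue-lem}
Let $s\geq1$, let $\varphi(x):=e(x)^s$, and let $\varphi^{(g)}$ be the $g$th derivative of~$\varphi$. Then
$$
\int_P\Td_F(P)\cdot\varphi^{(g)}(h_1+\cdots+h_g)=q^g\cdot c(g,q,s)\, .
$$
\end{lem}

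\begin{proof}
The Euler sequence gives $\Td_F(\P^{q-1})=\bigl(h/e(h)\bigr)^q$. For $\psi\in\Q[[x]]$, the substitution $x=\ell(y)$ shows that
$$
\int_{\P^{q-1}}\Td_F(\P^{q-1})\cdot\psi(h)=\Res_{x=0}\frac{\psi(x)\,dx}{e(x)^q}=\Res_{y=0}\frac{\psi\bigl(\ell(y)\bigr)\,\ell'(y)\,dy}{y^q}\, .
$$
We apply this in each of the $g$ variables. The integral in the lemma is then the coefficient of $(y_1\cdots y_g)^{q-1}$ in
$$
\varphi^{(g)}\bigl(\ell(y_1)+\cdots+\ell(y_g)\bigr)\cdot\ell'(y_1)\cdots\ell'(y_g)
=\frac{\partial^g}{\partial y_1\cdots\partial y_g}\,S_g(y_1,\ldots,y_g)^s\, .
$$
This coefficient is $q^g\cdot c(g,q,s)$.
\end{proof}

\begin{prop}
\label{formula-prop}
Let $\pi\colon W\to X$ and $N$ be as in Lemma~\textup{\ref{W-lem}}. For $s\geq1$ let $f(y):=s\,y^{s-1}/\ell'(y)$. Then $f\in\Zp[[y]]$, and the one-dimensional component of
$$
\zeta:=\pi_*\Bigl(\Td_F(W)\cdot f\bigl(e(c_1(N))\bigr)\Bigr)\in\CH(X)_\Q
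$$
is equal to
$$
q\cdot c(g,q,s)\cdot\frac{\theta^{g-1}}{(g-1)!}\, .
$$
\end{prop}

\begin{proof}
The first assertion follows from Lemma~\ref{honda-lem}(i). With $\varphi(x)=e(x)^s$ we have $f\bigl(e(x)\bigr)=\varphi'(x)$, because $e'(x)=1/\ell'\bigl(e(x)\bigr)$. Since $\nu$ is \'etale and $T_X$ is trivial, $\nu^*\Td_F(W)$ is the pull-back of $\Td_F(P)$. Flat base change and Taylor's formula now give
\begin{align*}
q_X^*\zeta&=\pr_{1,*}\bigl(\Td_F(P)\cdot\varphi'(q\theta+h_1+\cdots+h_g)\bigr)\\
&=\sum_{j=0}^g\,\frac{q^j\,\theta^j}{j!}\cdot\int_P\Td_F(P)\cdot\varphi^{(j+1)}(h_1+\cdots+h_g)\, .
\end{align*}
The one-dimensional component is the term $j=g-1$. By Lemma~\ref{residue-lem} it equals
$$
q^{2g-1}\cdot c(g,q,s)\cdot\frac{\theta^{g-1}}{(g-1)!}=q_X^*\left(q\cdot c(g,q,s)\cdot\frac{\theta^{g-1}}{(g-1)!}\right)\, .
$$
This proves the formula, since $q_{X,*}\,q_X^*=q^{2g}$ and hence $q_X^*$ is injective on $\CH(X)_\Q$.
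\end{proof}

\begin{exa}
Take $g=7$, $p=q=3$, $n=2$ and $s=5$. Then $W$ is a bundle over~$X$ with fibre $(\P^2)^7$, and $e(x)=x-\frac13x^9+x^{17}-\cdots$. The coefficient of $x^{21}$ in $e(x)^5$ is $55/9$. As $\ell(y)\equiv y$ modulo~$y^4$, we find
$$
c(7,3,5)=\frac{55}{9}\cdot\frac{21!}{(3!)^7}\, ,
$$
which is a $3$-adic unit. By Theorem~\ref{integrality-thm} and Proposition~\ref{formula-prop}, the class $3\cdot\theta^6/6!$ is $3$-integral. So on every principally polarized abelian sevenfold over~$k$, the class $\theta^6$ is divisible by~$3$ in $\CH_1(X)$ modulo torsion.
\end{exa}


\section{Denominators in Fourier duality}
\label{fourier-sec}

From now on $k$ is an algebraically closed field of arbitrary characteristic. For an abelian variety~$X$ over~$k$, let $\PP_X$ be the Poincar\'e bundle on $X\times X^t$, and let $\FF_X\colon\CH(X)_\Q\to\CH(X^t)_\Q$ be the Fourier transform. If $\lambda\colon X\to X^t$ is a principal polarization, we put $\theta:=\frac12\,(\id,\lambda)^*c_1(\PP_X)$. This is the class in $\CH^1(X)_\Q$ of any symmetric line bundle that defines~$\lambda$; in particular it is integral. Recall that
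$$
M_g=\prod_{p\leq g}\,p^{\lfloor\log_pg\rfloor^2}\, .
$$

\begin{thm}
\label{main-thm}
Let $X$ be a principally polarized abelian variety of dimension $g\geq1$ over an algebraically closed field. Then the class
$$
M_g\cdot\frac{\theta^{g-1}}{(g-1)!}\in\CH_1(X)_\Q
$$
is integral.
\end{thm}

\begin{proof}
Write $\gamma:=\theta^{g-1}/(g-1)!$. Assume first that $k$ has characteristic~$0$, and let $p$ be a prime. If $p>g$ then $\gamma$ is $p$-integral, because $p$ does not divide $(g-1)!$. If $p\leq g$, put
$$
m:=\lfloor\log_pg\rfloor\, ,\qquad n:=m+1\, ,\qquad q:=p^{m^2}\, .
$$
Then $n\geq2$ and $g<p^n$. By Proposition~\ref{unit-prop} there is an~$s$ for which $c(g,q,s)$ is a unit in~$\Zp$. By Proposition~\ref{formula-prop} and Theorem~\ref{integrality-thm}, the class $q\cdot c(g,q,s)\cdot\gamma$ is $p$-integral. Hence so is $q\cdot\gamma$. As $q$ divides~$M_g$, we conclude that $M_g\cdot\gamma$ is $p$-integral for every~$p$.

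Now suppose that $k$ has positive characteristic. The pair $(X,\lambda)$ lifts to a principally polarized abelian scheme $\mathcal{X}$ over the ring of Witt vectors of~$k$; see \cite{Oort}, Section~2.4. Let $K$ be the fraction field of this ring, and let $D$ be the divisor class on~$\mathcal{X}$ obtained by pulling back the Poincar\'e bundle along $(\id,\lambda)$. By what we have proved, there are a finite extension $K'$ of~$K$, a class $z\in\CH_1(\mathcal{X}_{K'})$ and an integer $a>0$ such that
$$
a\cdot\bigl(2^{g-1}(g-1)!\cdot z-M_g\cdot D^{g-1}\bigr)=0\qquad\text{in $\CH_1(\mathcal{X}_{K'})$.}
$$
The ring of integers of~$K'$ is a discrete valuation ring with residue field~$k$. The specialization map $\CH(\mathcal{X}_{K'})\to\CH(X)$ is a ring homomorphism (\cite{Fulton}, Section~20.3), and it sends $D$ to a class whose image in $\CH^1(X)_\Q$ is~$2\theta$. So the specialization of~$z$ represents $M_g\cdot\gamma$.
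\end{proof}

The divided powers of~\cite{MP} carry the result over to cycles of higher dimension.

\begin{cor}
\label{higher-cor}
In the situation of Theorem~\textup{\ref{main-thm}}, the class $M_g^{\,d}\cdot\theta^{g-d}/(g-d)!$ is integral for $1\leq d\leq g$.
\end{cor}

\begin{proof}
Let $z\in\CH_1(X)$ represent $M_g\cdot\gamma$. By \cite{MP}, Cor.~1.7, the ideal $\CH_{>0}(X)$ has divided powers for the Pontryagin product. So there is a class $z^{[d]}\in\CH_d(X)$ with $d!\cdot z^{[d]}=z^{*d}$. It remains to use Beauville's formula $\gamma^{*d}/d!=\theta^{g-d}/(g-d)!$ in $\CH(X)_\Q$; see \cite{Beauv}, \S~3.
\end{proof}

\subsection{Order of growth}
\label{growth-setup}
Let $\vartheta(x):=\sum_{p\leq x}\log p$. By the prime number theorem, $\vartheta(x)=x+o(x)$. Since $m^2=1+3+\cdots+(2m-1)$, we have
\begin{equation}
\label{logM}
\log M_g=\sum_{1\leq i\leq\log_2g}(2i-1)\cdot\vartheta\bigl(g^{1/i}\bigr)=\vartheta(g)+O\bigl(\sqrt g\bigr)\, .
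\end{equation}
The same computation shows that the primes $p\leq\sqrt g$ together contribute $O(\sqrt g)$ to $\log M_g$.

For $1\leq d<g$, let $N_{g,d}$ be the least positive integer such that the cohomology class of $N_{g,d}\cdot\theta^{g-d}/(g-d)!$ on a very general complex principally polarized abelian variety of dimension~$g$ is the class of a cycle with integer coefficients. Thus $N_{g,1}$ is the number~$N_g$ of the introduction. Engel and Schreieder prove in \cite{ES}, Thm.~1.1 that $N_{g,d}$ is divisible by all primes $p\leq(g-d+1)/2$.

\begin{cor}
\label{growth-cor}
\textup{(i)} The number $N_g$ divides~$M_g$. Every prime~$p$ with $\sqrt g<p\leq g/2$ divides $N_g$ exactly once.

\textup{(ii)} For fixed $d\geq1$ and $g\to\infty$ we have
$$
\Bigl(\frac12+o(1)\Bigr)\cdot g\;\leq\;\log N_{g,d}\;\leq\;\Bigl(1+\frac12+\cdots+\frac1d+o(1)\Bigr)\cdot g\, .
$$
\end{cor}

\begin{proof}
A prime $p>\sqrt g$ divides $M_g$ at most once, so (i) follows from Theorem~\ref{main-thm} and the result just quoted. That result also gives the lower bound in~(ii).

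By Cor.~\ref{higher-cor}, the number $N_{g,d}$ divides both $M_g^{\,d}$ and $(g-d)!$. So a prime $p>\sqrt g$ occurs in it with exponent at most $\min\bigl(d,\lfloor g/p\rfloor\bigr)$, which is the number of $i\in\{1,\ldots,d\}$ with $p\leq g/i$. The remaining primes contribute $O(d\sqrt g)$ to $\log N_{g,d}$. Hence
$$
\log N_{g,d}\leq\sum_{i=1}^d\,\vartheta(g/i)+O\bigl(d\sqrt g\bigr)\, ,
$$
which gives the upper bound.
\end{proof}

Next we drop the principal polarization. The reduction by isogenies that we use is the one by which Grabowski~\cite{Grabowski} treated the integral Hodge conjecture for abelian threefolds; see also~\cite{BdGF}.

\begin{thm}
\label{fourier-thm}
Let $X$ be an abelian variety of dimension $g\geq1$ over an algebraically closed field. Then for every $D\in\CH^1(X)$ the class $M_g\cdot\FF_X(D)\in\CH(X^t)_\Q$ is integral.
\end{thm}

\begin{proof}
The operator $(2g)!\cdot\FF_X$ is given by an integral correspondence, and the group $\Pic^0(X)$ is divisible. So $\FF_X(D)$ is integral if $D\in\Pic^0(X)$. Modulo $\Pic^0(X)$ every divisor class is a difference of two ample symmetric classes. We may therefore assume that $D$ is ample and symmetric.

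Dividing by a maximal isotropic subgroup scheme of the kernel of the polarization defined by~$D$, we obtain an isogeny $u\colon X\to Y$ such that $D$ is the pull-back of a class that defines a principal polarization $\lambda\colon Y\to Y^t$; see \cite{Mumford}, \S~23. Let $\theta\in\CH^1(Y)_\Q$ be the symmetric class of this polarization. The class $D-u^*\theta$ is symmetric and lies in $\Pic^0(X)_\Q$, so it is zero. By \cite{Beauv}, \S\S~2 and~3, we have $\FF_X\circ u^*=(u^t)_*\circ\FF_Y$ and $\FF_Y(\theta)=(-1)^{g-1}\cdot\lambda_*\bigl(\theta^{g-1}/(g-1)!\bigr)$. Hence
$$
M_g\cdot\FF_X(D)=(-1)^{g-1}\cdot(u^t\circ\lambda)_*\left(M_g\cdot\frac{\theta^{g-1}}{(g-1)!}\right)\, ,
$$
and this is integral by Theorem~\ref{main-thm}.
\end{proof}

\begin{cor}
\label{hodge-cor}
Let $X$ be an abelian variety of dimension $g\geq1$ over~$k$.

\textup{(i)} If $k=\mathbb{C}$ and $\alpha\in H^{2g-2}(X,\Z)$ is a Hodge class, then $M_g\cdot\alpha$ is the class of a one-cycle with integer coefficients.

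\textup{(ii)} Let $k$ be the algebraic closure of a finitely generated field~$k_0$ over which $X$ is defined, and let $l\neq\operatorname{char}(k)$ be a prime. If $\alpha\in H^{2g-2}\bigl(X,\Z_l(g-1)\bigr)$ is fixed by an open subgroup of $\operatorname{Aut}(k/k_0)$, then $M_g\cdot\alpha$ lies in the image of $\CH_1(X)\otimes\Z_l$.
\end{cor}

\begin{proof}
(i) The Fourier transform gives an isomorphism $H^2(X^t,\Z)\to H^{2g-2}(X,\Z)$ that identifies the Hodge classes on the two sides; see \cite{Beauv}, Prop.~1. By the Lefschetz theorem on $(1,1)$-classes, $\alpha$ is the cohomology class of $\FF_{X^t}(D)$ for some $D\in\CH^1(X^t)$. Apply Theorem~\ref{fourier-thm} and take the one-dimensional component.

(ii) The Fourier transform is also a Galois equivariant isomorphism in integral $l$-adic cohomology; see \cite{BdGF}, Section~3.1. The Tate conjecture for divisors holds on~$X^t$ by the work of Tate, Zarhin, Mori and Faltings; see \cite{Tate}, \S~5. It holds with coefficients in~$\Z_l$, because the cokernel of the cycle class map for divisors is torsion-free by the Kummer sequence. We conclude as in~(i).
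\end{proof}

Our last application is a quantitative form of the relation between one-cycles and direct factors of Jacobians that was studied in \cite{BdGF} and~\cite{Voisin}. By \cite{EGFS}, the factor in the statement cannot in general be replaced by~$1$.

\begin{cor}
\label{jac-cor}
Let $X$ be a complex abelian variety of dimension $g\geq1$. Then multiplication by~$M_{2g}$ on~$X$ factors through a product of Jacobians of curves. If $X$ is principally polarized, so does multiplication by~$M_g$.
\end{cor}

\begin{proof}
The mixed K\"unneth summand of $H_2(X^t\times X,\Z)$ is
$$
H_1(X^t,\Z)\otimes H_1(X,\Z)=\End\bigl(H_1(X,\Z)\bigr)\, .
$$
Let $(u,v)\colon C\to X^t\times X$ be a morphism from a smooth connected projective curve. The mixed component of $(u,v)_*[C]$ is the image under $u_*\otimes v_*$ of the mixed component of the diagonal of~$C$. Up to a universal sign, it is therefore the endomorphism of $H_1(X,\Z)$ induced by
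$$
X=\Pic^0(X^t)\xrightarrow{\ u^*\ }J(C)\xrightarrow{\ v_*\ }X\, .
$$
It follows that if some one-cycle on $X^t\times X$ has mixed component $\pm M\cdot\id$, then multiplication by~$M$ factors through the product of the Jacobians of the normalizations of its components.

The identity is a Hodge class on $X^t\times X$, so Cor.~\ref{hodge-cor} gives such a cycle with $M=M_{2g}$. If $\lambda$ is a principal polarization, the homology class of $\theta^{g-1}/(g-1)!$ is $\pm\sum_ie_i\wedge f_i$ for a symplectic basis $\{e_i,f_i\}$ of $H_1(X,\Z)$. Its push-forward under $(\lambda,\id)$ has mixed component $\pm\id$. So Theorem~\ref{main-thm} gives such a cycle with $M=M_g$.
\end{proof}

\begin{rem}
The cycles that we obtain are integral combinations of curves, with coefficients of both signs in general. So Theorem~\ref{main-thm} bounds the greatest common divisor of the degrees of the curves on~$X$, but gives no bound for the least degree of a curve. Nor do we determine $N_g$ exactly: the exponents of the primes $p\leq\sqrt g$ are only bounded, and for $g/2<p<g$ we show only that the exponent is $0$ or~$1$. It is this second range that accounts for the gap between the constants $\frac12$ and~$1$ in the estimate for $\log N_g$.
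\end{rem}


\end{document}
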